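\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\bm}{\mathbf m}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\dist}{\operatorname{dist}}

\title{K-polystable toric manifolds without extremal metrics or minimizing weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K-polystability cannot replace properness in the existence theorem for minimizers of the modified $K$-energy on toric manifolds. Donaldson's toric conjecture fails in every dimension $n\ge3$, and its version for extremal metrics fails for surfaces. For $n\ge5$ it fails even if irrational test configurations are allowed.
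\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The Yau--Tian--Donaldson problem asks for a stability condition equivalent to the existence of an extremal K\"ahler metric. On a toric manifold this is a variational problem for convex functions. Zhou and Zhu [ZZ2] proved that it has a weak solution when the modified $K$-energy is proper. In this paper we study how far that hypothesis can be weakened.

Let $P\subset\R^n$ be a Delzant polytope with rational vertices, and let $d\sigma$ be the lattice measure on $\partial P$. A dilate of $P$ defines a polarized toric manifold $(M,H)$. There is a unique affine function $A$ such that
$$L(f)=\int_{\partial P}f\,d\sigma-\int_PAf\,dx$$
vanishes on affine functions. Up to constants, the modified $K$-energy is
$$\mathcal F(u)=-\int_P\log\det(D^2u)\,dx+L(u),$$
where $D^2u$ is the almost everywhere defined Hessian. Following [ZZ2], a \emph{weak minimizer} is a function that minimizes $\mathcal F$, with finite value, among convex functions with integrable boundary values. An extremal metric in $c_1(H)$ can be taken torus invariant, and its symplectic potential is then a weak minimizer ([D1], [ZZ2]). The metric has constant scalar curvature (cscK) when $A$ is constant.

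\begin{defi}
$(M,H)$ is relatively K-polystable if $L(f)>0$ for every non-affine convex piecewise linear (PL) function $f$ with rational coefficients. It is K-polystable if the Donaldson--Futaki invariant $\DF$ is nonnegative on all normal ample test configurations, toric or not, and vanishes only on products.
\end{defi}

By Chen--Cheng [CC] and He [He], properness gives a smooth extremal metric. By Li--Lian--Sheng [LLS], it is enough that $L$ be positive on all non-affine convex functions with integrable boundary values. For general manifolds, existence is characterized by strengthened forms of K-stability ([BJ], [DZ], [Tr]). Donaldson [D1] conjectured that on a toric manifold the rational PL functions already suffice, and he proved this for cscK metrics on surfaces [D2]. The case of toric threefolds is listed as open in [De]. Recently Liu [Liu] announced a counterexample to the general conjecture. It is a non-toric fivefold, ruled over a product of curves of high genus.

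Our main theorem settles the toric conjecture in every dimension.

\begin{theo}\label{main}
{\rm(a)} For every $n\ge3$ there is a K-polystable polarized toric manifold of dimension $n$ on which $\mathcal F$ has no weak minimizer. In particular, it has no cscK metric in $c_1(H)$.

{\rm(b)} There is a relatively K-polystable polarized toric surface on which $\mathcal F$ has no weak minimizer. In particular, it has no extremal metric in $c_1(H)$.
\end{theo}

Both dimensions are the least possible, by [D2] and the trivial case of $\mathbb P^1$. The obstruction is a PL function with an irrational crease. In view of Liu's example, Tian and Zhang [TZ] suggested repairing the conjecture by admitting test configurations with real polarizations. On toric surfaces, PL functions with real coefficients do detect stability; see [D1], [WZ]. In higher dimensions the repair fails.

\begin{theo}\label{curved}
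For every $n\ge5$ there is a polarized toric manifold of dimension $n$, with $A$ constant, such that:
\begin{enumerate}
\item $L(f)>0$ for every non-affine convex PL function with real coefficients;
\item $\DF>0$ for every normal test configuration with a real ample polarization, toric or not, other than a product;
\item $\mathcal F$ has no weak minimizer, and there is no cscK metric in $c_1(H)$.
\end{enumerate}
\end{theo}

We do not know whether such examples exist in dimensions $3$ and $4$. To pass from toric to arbitrary test configurations we prove the following.

\begin{theo}\label{equiv}
A relatively K-polystable polarized toric manifold with $A$ constant is K-polystable.
\end{theo}

The idea of a momentum profile with an irrational double root comes from [ACGT] and is also the basis of [Liu]. There the root is produced by negative curvature of the base. Here it is produced by edges with half-integer slope, and the smoothness and rationality of the polytope are obtained from Kamke's theorem on power sums. Theorem \ref{curved} also uses a semistable polygon on which $L$ vanishes at smooth non-affine convex functions. A polygon with that property was given in [TZ]. Theorem \ref{equiv} starts from the equivariant degeneration of filtrations of Codogni--Stoppa [CS]. For semistability the reduction to equivariant configurations is known ([CS], [TZ]), and our contribution is the case of equality.

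In Section 1 we reduce $L$ to lower dimensions and give an obstruction to weak minimizers. Section 2 contains the arithmetic. The examples are constructed in Sections 3 and 4. Section 5 treats general test configurations, and the theorems are proved in Section 6.

\section{Reduction of $L(f)$}

We call a continuous convex function $f$ \emph{null} if $L(f)=0$.

Let $T$ be a positive integer. A \emph{$T$-profile} on an interval $[a,b]$ with rational ends is a positive concave rational PL function $h$ with the following properties. The slopes of $Th$ lie in $\frac12\Z$, and the first and last are integers. At each kink the slope drops by $\frac12$, or by $1$ from an integer. Put $\beta=1$ where the slope is an integer and $\beta=\frac12$ elsewhere. Consecutive primitive normals of the polygon $\{|Y|\le Th(x)\}$ have determinant $\pm1$, so it is Delzant. On its non-vertical edges $d\sigma=\beta\,dx$.

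Part (i) of the next lemma is a fibrewise form of the convexity argument in [ZZ1].

\begin{lem}\label{red}
Let $h>0$ be continuous and concave on a polytope $\Omega$. Let $\mu_1$ be a positive measure and $\mu_2$ a signed measure on $\Omega$. For $f$ continuous and convex on $\{x\in\Omega,\ |y|\le h(x)\}$ put
$$\hat\Lambda(f)=\frac12\int\big(f(x,h)+f(x,-h)\big)d\mu_1+\frac12\int\!\!\int_{-h}^hf\,dy\,d\mu_2.$$
Assume one of the following.

{\rm(i)} $\mu_1-\frac12h\mu_2^-$ is a positive measure with support $\Omega$, and $\bar f(x)=f(x,0)$.

{\rm(ii)} $h$ is affine, $\mu_1$ has support $\Omega$, and $\bar f(x)=\frac12\int_{-1}^1f(x,\theta h(x))d\theta$.

Then $\bar f$ is convex and $\hat\Lambda(f)\ge\int\bar f\,(d\mu_1+h\,d\mu_2)$. Equality holds if and only if $f=\bar f+ky$ with $k$ constant.
\end{lem}

\begin{proof}
In case (i), the function $\varphi(y)=\frac12(f(x,y)+f(x,-y))-f(x,0)$ satisfies $0\le\varphi(y)\le|y|\varphi(h)/h$. So the difference of the two sides is at least $\int\varphi(h)(d\mu_1-\frac12h\,d\mu_2^-)$. In case (ii), use $f(x,h)+f(x,-h)\ge2\bar f(x)$. In both cases equality means that $f$ is affine in $y$. The Hessian of $f$ is a positive semidefinite measure, so $f_{yy}=0$ implies that $f_y$ is constant.
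\end{proof}

We shall often use the following fact. If $K$ is a Lipschitz function on $\R$ vanishing outside $[a,b]$, and $K''$ is a measure, then $\int f\,dK''=\int Kf''$ for continuous convex $f$ on $[a,b]$. A measure on $[a,b]$ has the form $K''$ exactly when it annihilates affine functions.

\begin{lem}\label{nomin}
Let $x$ be one of the coordinates, and let $\gamma$ be a concave function of the others whose graph meets the interior of $P$. If $(x-\gamma)_+$ is null, then $\mathcal F$ has no weak minimizer.
\end{lem}

\begin{proof}
Suppose $u$ is one. Let $\varphi_\epsilon$ vanish on $(-\infty,0]$ and satisfy $\varphi_\epsilon''=\epsilon^{-1}1_{[0,\epsilon]}$. The function $f=\varphi_\epsilon(x-\gamma)$ is convex and within $\epsilon$ of $(x-\gamma)_+$, so $L(f)\le C\epsilon$. Let $\Sigma_\epsilon$ be the part of $\{0<x-\gamma<\epsilon\}$ in a fixed interior ball centred on the graph. Since $\mathcal F(u+\theta f)\ge\mathcal F(u)$ for $\theta>0$, Fatou's lemma and the Cauchy--Schwarz inequality give
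$$C\epsilon\ge\int_Pu^{ij}f_{ij}\ge\frac1\epsilon\int_{\Sigma_\epsilon}\frac1{u_{xx}}\ge\frac{|\Sigma_\epsilon|^2}{\epsilon\int_{\Sigma_\epsilon}u_{xx}}.$$
As $|\Sigma_\epsilon|$ is comparable to $\epsilon$, the integrals $\int_{\Sigma_\epsilon}u_{xx}$ stay away from $0$. This contradicts the local integrability of the pointwise Hessian of $u$.
\end{proof}

\section{Rational points with prescribed moments}

Fix $d\ge2$. For $z\in\R$ or $z\in\R^2$, let $\bm(z)$ be the vector of monomials of degrees $1,\dots,d$ in $z$.

We use Kamke's theorem [Ka]. There are positive integers $N_0,q_0$ and positive numbers $i_1$ and $i_j<J_j$ $(2\le j\le d)$ with the following property. If $Z_1,\dots,Z_d$ are integers divisible by $q_0$, with $Z_1>i_1$ and $i_jZ_1^j<Z_j<J_jZ_1^j$, then the system $\sum_{k=1}^{N_0}z_k^j=Z_j$, $1\le j\le d$, has a solution in nonnegative integers.

\begin{lem}\label{block}
For every open ball $\Delta$ in $\R$ or $\R^2$ there are an integer $N$ and a nonempty open set $U$ such that each rational point of $U$ equals $\sum_{k=1}^N\bm(z_k)$, for rational points $z_k\in\Delta$ with distinct first coordinates.
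\end{lem}

\begin{proof}
Consider $\R$ first. By scaling in Kamke's theorem, every rational $p$ with $0<p_1<1$ and $i_jp_1^j<p_j<J_jp_1^j$ is the moment vector of $N_0$ rationals $z_k\in[0,1]$. These may coincide.

To separate them, fix $e>d(d+1)/2$. There are of order $l^e$ subsets of $\{1,\dots,l\}$ with $e$ elements, and they have only $O(l^{d(d+1)/2})$ moment vectors. So arbitrarily many of them share a moment vector. Apply the Erd\H os--Rado sunflower lemma, remove the common part, and divide by $l$. We obtain more than $N_0e$ disjoint nonempty sets $D_i\subset[0,1]\cap\Q$ with the same moments and the same cardinality, which is at most $e$. Replace each $z_k$ in turn by a set $z_k+D_i$ missing the points already chosen. This is possible because each such point excludes at most one $i$. Finally map $[0,2]$ into $\Delta$ by a rational affine map. These operations change $p$ by a fixed invertible rational affine map.

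In $\R^2$, take $d+1$ concurrent non-vertical rational lines, and on them segments in $\Delta$ with disjoint projections to the first axis. Use the first case on each segment. A polynomial of degree at most $d$ that is constant on each line is constant. Hence the planar moments are a surjective rational affine function of the moments along the lines. Such a map sends the rational points of an open set onto the rational points of its open image.
\end{proof}

\begin{lem}\label{arith}
Let $O$ be open in $\R$ or $\R^2$. Let $\kappa\ne0$ be a positive measure with continuous density and compact support in $O$. Let $T\to\infty$ along a sequence of integers.

{\rm(a)} Suppose that integers $n_T$ and rational vectors $p_T$ satisfy $n_T/T\to\kappa(O)$ and $p_T\to\int\bm\,d\kappa$. Then for large $T$ there is a set $Z_T$ of $n_T$ rational points with distinct first coordinates, in a fixed compact subset of $O$, such that
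$$T^{-1}\sum_{z\in Z_T}\bm(z)=p_T,\qquad T^{-1}\sum_{z\in Z_T}\delta_z\to\kappa .$$

{\rm(b)} Let $G_T\to G$ be polynomial maps of degree at most $d$, with $G_T$ rational. Assume that no nontrivial combination of the components of $G$ is constant. If rational vectors $y_T$ tend to $\int G\,d\kappa$, the first equation can be replaced by $T^{-1}\sum G_T(z)=y_T$, for suitable $n_T$.
\end{lem}

\begin{proof}
(a) Choose a closed ball in $O$ whose projection to the first axis misses that of $\operatorname{supp}\kappa$, and take $N,U$ from Lemma \ref{block}. Choose $n_T-N$ points of $\operatorname{supp}\kappa$ whose counting measure, divided by $T$, tends to $\kappa$. Move them by $z\mapsto z+\nabla(\theta\cdot\bm)(z)$. As functions of $\theta$, their normalized moments converge in $C^1$. The differential of the limit at $0$ is the Gram matrix of the gradients of the monomials in $L^2(\kappa)$, which is invertible. So there are $\theta_T\to0$ for which $Tp_T-\sum\bm(z)$ is a given point of $U$. Perturb the points to rational ones with distinct first coordinates, so that this vector stays in $U$. Then add the $N$ points of Lemma \ref{block}.

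(b) Choose $n_T$ as in (a). The equations are rational and linear in $p_T$, and the limiting system has full rank. So they have rational solutions $p_T\to\int\bm\,d\kappa$.
\end{proof}

\section{An irrational crease}

We start from affine functions $w$, $B$, $h_0=r-x$ and a polynomial $K_0$ with $K_0''=w-Bh_0$ and a double zero $t$. Put $g=(Bh_0/w)(t)$. There are two sets of data:
\begin{align*}
\text{(I)}\quad&w=1,\quad B=\tfrac98x,\quad r=2,\quad K_0=\tfrac3{32}\big((x-1)^2-\tfrac13\big)^2,\quad t=1+\tfrac1{\sqrt3};\\
\text{(II)}\quad&w=x,\quad B=x-1,\quad \tfrac{24}5\le r\le5,\quad K_0=\tfrac1{12}\big(x^2-rx-\tfrac12r^2+3r\big)^2,\\
&t=\tfrac12r+\tfrac12\sqrt{3r(r-4)}.
\end{align*}
In both cases $w$, $B$ and $h_0$ are positive at $t$. In (I), $g=\frac34$. In (II), $g=1-r(r-4)/(2t)$ and $\frac12<h_0(t)<\frac34$. For $r=\frac{24}5$ we have $t=(12+6\sqrt2)/5$ and $g=0.53\ldots$, while $g<\frac12$ for $r=5$.

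\begin{lem}\label{shoot}
Suppose $\frac12<g<1$. There are points $t<x_1<x_2<b_0$, as close to $t$ as we wish, with the following property. Let $\beta=\frac12$ on $(x_1,x_2)$ and $\beta=1$ elsewhere. Let $e$ be a bounded function supported in $(x_1,x_2)$ with small $L^1$ norm. For each small $\epsilon>0$ there are $b$ near $b_0$ and a positive measure $\kappa$, with continuous density supported in $[b-2\epsilon,b-\epsilon]$, such that the functions defined by
$$h=h_0-\int(x-\xi)_+d\kappa(\xi),\qquad K''=\beta w-Bh+e,\qquad K=K_0\text{ near }t$$
satisfy
\begin{equation}\label{model}
h(b)=K(b)=0,\qquad K'(b)<0,\qquad K>0\text{ on }(t,b).
\end{equation}
The mirror statement holds to the left of $t$, with an endpoint $a$.
\end{lem}

\begin{proof}
Let $k(0)=k'(0)=0$, with $k''=1-g$ on $[0,1]$ and $k''=\frac12-g$ afterwards. The first positive zero of $k$ is simple. This remains true if $k''$ is put back to $1-g$ just before that zero. With $x=t+\delta\xi$ and $K=\delta^2w(t)k$, this is the limit as $\delta\to0$ of our equation for $\kappa=0$, $e=0$. So we obtain $x_1,x_2$ and a simple first zero $b_0>x_2$, which persists for small $e$.

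For $b$ near $b_0$, place a bump $\kappa$ of fixed shape on $[b-2\epsilon,b-\epsilon]$, with its mass determined by $h(b)=0$. The mass is of order $1/\epsilon$, and $K$ changes by $O(\epsilon)$ in $C^1$. The intermediate value theorem gives $b$ with $K(b)=0$.
\end{proof}

\begin{prop}\label{irr}
There are a rational Delzant polygon, and a rational Delzant $3$-polytope with $A$ constant, with the following property. $L\ge0$ on continuous convex functions, and the null functions are the sums of an affine function and $k(x-t)_+$, $k\ge0$, where $t$ is irrational and $\{x=t\}$ meets the interior.
\end{prop}

\begin{proof}
Use (I), or (II) with $r=\frac{24}5$. Apply Lemma \ref{shoot} with $e=0$ on both sides of $t$, with $[a,b]$ so short that $0<Bh_0<w$ on it.

For large $T$, replace $x_1,x_2,b$ and $m=-K'(b)/w(b)$ by rationals converging to them, and keep the same names. For $x\ge t$ put
$$h_T=h_0-\frac{(x-x_1)_++(x-x_2)_+}{2T}-\frac1T\sum_{\xi\in Z_T}(x-\xi)_+ .$$
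Let $K_T''=\beta w-Bh_T$, with $K_T=K_0$ near $t$. We require
\begin{equation}\label{exact}
h_T(b)=m/T,\qquad K_T(b)=0,\qquad K_T'(b)=-mw(b).
\end{equation}
A kink at distance $d=b-\xi$ contributes to the three left sides $T^{-1}$ times
\begin{equation}\label{kink}
-d,\qquad \tfrac16B(b)d^3-\tfrac1{12}B'd^4,\qquad\tfrac12B(b)d^2-\tfrac16B'd^3 .
\end{equation}
These polynomials have degrees $1,4,3$. All other terms are rational, and the limiting equations hold by \eqref{model}. So Lemma \ref{arith}(b) gives $Z_T$. We do the same to the left of $t$.

Then $h_T$ is a $T$-profile. Since $K_T\to K$ in $C^1$ and $K_T=K_0$ on a fixed neighbourhood of $t$, we have $K_T>0$ on $(a,b)\setminus\{t\}$ for large $T$. Extend $K_T$ by zero. By \eqref{exact},
\begin{equation}\label{Kpp}
K_T''=(\beta w-Bh_T)dx+Twh_T(\delta_a+\delta_b).
\end{equation}

In case (I), take $P=\{|Y|\le Th_T(x)\}$ and $A=B/T$. In case (II), take
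$$P=\{|Y|\le Th_T(x),\ |Z|\le Tx\},\qquad A=1/T.$$
This polytope is Delzant, because the matrix of normals at a vertex is block triangular. Put $y=Y/T$ and $z=Z/T$, and in case (II) remove $z$ by Lemma \ref{red}(ii). In both cases we are left, up to a positive factor, with the functional $\hat\Lambda$ for
$$\mu_1=\beta w\,dx,\qquad\mu_2=-B\,dx+Tw(\delta_a+\delta_b).$$
Since $2\beta w\ge w>Bh_T$, Lemma \ref{red}(i) reduces it to \eqref{Kpp}, that is, to $\int K_T\bar f''$. This vanishes on affine functions, so $A$ is the correct affine function. It is nonnegative, and it vanishes exactly when $\bar f''$ is supported at $t$.
\end{proof}

\section{A curved crease}

In this section we prove the following.

\begin{prop}\label{five}
There is a rational Delzant $5$-polytope, with $A$ constant, such that $L\ge0$ on continuous convex functions and the null functions are the sums of an affine function and $k(x-\gamma)_+$, $k\ge0$. Here $\gamma$ is a concave function of one other coordinate, and its graph crosses the interior. It is smooth and strictly concave on an interval.
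\end{prop}

We use the data (II) with $r+s$ in place of $r$. Thus $h_0=r+s-x$, $K_0=K_0(x,s)$, and the double zero $t(s)$ moves on a hyperbola, with $t''<0$. The hyperbola passes through $(x,r+s)=(0,0)$, so its rational points are dense. We write $t=t(0)$ and $\mu_*=\partial_x^2K_0(t,0)>0$.

The polytope will be a bundle of threefolds like those of Section 3, over a polygon $\{|y_2|\le q(v)\}$. The parameter is $s=\tau v$, with $\tau$ very small. We first build a real model, then make it rational, and then estimate $L$.

\subsection{The model}
We shall raise $\beta$ from $\frac12$ to $1$ on six thin strips, bounded by consecutive pairs of the lines $x=\xi_j+\eta_js$, where $\xi_1<\dots<\xi_{12}$. Since $w=x$, this adds to $\beta w\,dx$ the mass and first moment
$$\Pi_0(s)=\tfrac14\sum(-1)^j(\xi_j+\eta_js)^2,\qquad\Pi_1(s)=\tfrac16\sum(-1)^j(\xi_j+\eta_js)^3.$$
Let $\Psi(\eta)\in\R^6$ consist of $\sum\eta_j$ and the five non-constant coefficients of $\Pi_0,\Pi_1$.

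\begin{lem}\label{strips}
In any interval one can choose the $\xi_j$, with strips of arbitrarily small width at $s=0$, so that $\Psi$ is onto and small values are attained at small $\eta$.
\end{lem}

\begin{proof}
Up to constant factors, the derivative in $\eta_j$ of the five coefficients is $(\xi,\eta,\xi^2,\xi\eta,\eta^2)$, evaluated at $(\xi_j,\eta_j)$. Choose five points with distinct $\xi$ at which these vectors are independent, and a sixth that makes the sum of the $\eta$'s zero. Use each point for both sides of a strip. This is a zero of $\Psi$, and it is regular, because turning both sides of the sixth strip changes only $\sum\eta_j$. A regular zero persists when the strips are opened slightly. Each component of $\Psi$ is homogeneous of positive degree in $\eta$, and the claims follow by scaling.
\end{proof}

\emph{The base.} Fix a small $\vartheta>0$. For $v\ge1$ start from $q=2(2-v)$, with $\alpha=1$ up to $1+\vartheta$ and $\alpha=\frac12$ afterwards. The solution of
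$$V''=\alpha-q/2,\qquad V(1)=V'(1)=0$$
is $\frac16(v-1)^3-\frac14(v-1-\vartheta)_+^2$. Its first zero after $1$ is simple and lies in $(1+\vartheta,1+2\vartheta)$. As in Lemma \ref{shoot}, put $\alpha$ back to $1$ just before this zero, and subtract $\int(v-\zeta)_+d\kappa'(\zeta)$ from $q$ for a narrow bump $\kappa'$. We obtain $c\in(1+\vartheta,1+2\vartheta)$ with
$$q(c)=V(c)=0,\qquad V'(c)<0,\qquad V>0\text{ on }(1,c).$$
Put $q=2$, $\alpha=1$, $V=0$ on $[0,1]$, and extend evenly to $[-c,c]$. Then
\begin{equation}\label{base}
\frac{2\alpha}q\ge\frac{1+\vartheta}2,\qquad\int_1^cV\le\vartheta^4,\qquad\int_1^cq\,(v-1)^2\ge\frac{\vartheta^3}3.
\end{equation}
Now choose $r\in[\frac{24}5,5]$, with $r$ and $t$ rational, so that $g-\frac12$ is positive and very small. On a neighbourhood of $t$ we then have
\begin{equation}\label{margin}
\Big(B+\frac w2\Big)h_0<w,\qquad\frac Bw-\frac1{2h_0}<\frac\vartheta2 .
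\end{equation}
The interval $[a,b]$ is taken inside this neighbourhood. On each side of $t$ we fix a compact interval $J$ inside the interval where $\beta=\frac12$, and a Lipschitz probability density $\chi$ supported in $J$.

\emph{The right half.} Put six strips in $J$, and apply Lemma \ref{shoot} at $s=0$ with $e=w/2$ on the strips. From now on $\beta=1$ on the strips. We let the kinks move with $s$, placing them at $x=b-d$ with $d=d_0+d_1s$. Their distribution $\kappa$ is a multiple of a product measure in $(d_0,d_1)$. Its $d_0$-marginal is given by Lemma \ref{shoot}, and its $d_1$-marginal satisfies
\begin{equation}\label{vel}
\int d_1\,d\kappa=1,\quad\int d_1^2\,d\kappa=m_2,\quad\int d_1^3\,d\kappa=\tfrac12,\quad\int d_1^4\,d\kappa=\tfrac14 .
\end{equation}
Here $m_2>1$ is an absolute constant, chosen below. For small $\epsilon$ the total mass is large, so the Hankel matrix of these moments is positive definite. They are therefore the moments of a continuous density with compact support.

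Define $h(x,s)$ and $K(x,s)$ as before, with $K=K_0$ near $t$. By \eqref{kink}, up to terms independent of $s$,
\begin{align*}
h(b,s)&=s-\textstyle\int d\,d\kappa,\\
K(b,s)&=K_0(b,s)+b\Pi_0-\Pi_1+\textstyle\int\big(\frac16B(b)d^3-\frac1{12}d^4\big)d\kappa,\\
K_x(b,s)&=\partial_xK_0(b,s)+\Pi_0+\textstyle\int\big(\frac12B(b)d^2-\frac16d^3\big)d\kappa.
\end{align*}
The leading terms of $K_0(b,s)$ and $\partial_xK_0(b,s)$ are $s^4/48$ and $s^3/12$. So \eqref{vel} cancels the top coefficient in each line. By Lemma \ref{strips}, the slopes $\eta_j$ can be chosen to cancel the other five non-constant coefficients. Thus, identically in $s$,
\begin{equation}\label{right}
h(b,s)=K(b,s)=0,\qquad K_x(b,s)=K_x(b,0)<0.
\end{equation}

Put $\rho=wh$. Choose $\bar x_0,\bar x_1$ so that the polynomial
$$\Phi(s)=\int_{t+t'(0)s}^b(x-\bar x_0-\bar x_1s)\rho\,dx$$
is $O(s^2)$. Let $\Phi_0$ be defined in the same way from $h_0$. The barycentre of $wh_0$ on an interval is a smooth function of $s$ and of the endpoints, even where they coincide. Hence $\Phi_0''(0)=O(b-t)$, and $\bar x_0-t$ and $b-\bar x_0$ are comparable to $b-t$ when $\epsilon$ is small. The kinks change the coefficients of $1,s,s^2$ through the moments $\int d_0^id_1^jd\kappa$ with $i+j\ge2$, $j\le2$. All of these except $m_2$ are $O(\epsilon)$. Therefore
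$$\Phi''(0)=\Phi_0''(0)-m_2b(b-\bar x_0)+O(\epsilon).$$
Choosing $m_2$ large, we get $0<-\Phi''(0)\le C(\bar x_0-t)$, with $C$ independent of $\vartheta$ and $r$. Put $\theta(v)=\lambda(v-1)+\frac12t''(0)(v-1)^2$, and define $\lambda$ by
\begin{equation}\label{third}
\Phi''(0)\int_1^cV+(t-\bar x_0)\mu_*\int_1^cq\,\theta=0 .
\end{equation}
By \eqref{base}, $\lambda>0$ if $\vartheta$ was chosen small enough.

\emph{The left half.} Here we take $s=0$, and use strips with sides $x=\xi_j+\eta_jv$. Let $c_2=\int v^2q/\int q$ and $x_*=\int x\chi$. For small $\epsilon_0>0$, Lemma \ref{strips} gives small slopes with
$$\sum\eta_j=0,\qquad\Pi_0(v)=\Pi_0(0)+\epsilon_0v^2,\qquad\Pi_1(v)=\Pi_1(0)+\epsilon_0x_*v^2 .$$
The lines are disjoint and stay in $J$ for $|v|\le 2c$. Apply Lemma \ref{shoot}, taking for $e$ the contribution of the strips at $v=0$ plus $\epsilon_0c_2\chi$. Call the resulting measure $\kappa''$, and put $m'=K'(a)>0$. Then on $[a,t]$, for every $|v|\le c$,
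\begin{equation}\label{left}
(\beta w-Bh)dx+m'\delta_a=K_v''+\epsilon_0(v^2-c_2)\chi\,dx .
\end{equation}
Here $K_v$ vanishes outside $[a,t]$, equals $K$ on $[a,t]\setminus J$, and is close to $K$ on $J$. In particular $K_v\ge c_0\dist(x,\{a,t\})^2$ on $[a,t]$. Here and below, $c_0$ and $C$ denote positive constants independent of $T$.

\subsection{The rational polytope}
Let $T\to\infty$. We replace the endpoints and the lines where $\alpha$ or $\beta$ jumps by rational ones converging to them, and keep the notation. A kink of \emph{size} $k$ is a drop of slope by $k$.

\emph{Step 1. The right half.} Put a kink of size $1/(2T)$ on each line where $\beta$ jumps, and kinks of size $1/T$ on the lines given by a set $Z_T\subset\Q^2$. We require \eqref{exact} identically in $s$, with $m$ a rational constant converging to $-K_x(b,0)/w(b)$. These are eleven equations. The coefficients in $s$ of \eqref{kink} are polynomials in $(d_0,d_1)$, whose leading parts are the monomials of degrees $1$, $4$ and $3$. So \eqref{right} and Lemma \ref{arith}(b) give $Z_T$.

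Choose $N$ so that $N$ times the velocity of every line is an even integer. Then choose an integer $D$, and put
$$\tau=N/D,\qquad s=\tau v,\qquad T'=TD .$$
We take $D$ so large that the lines are disjoint for $|v|\le2c$ and $\tau^2T'=\tau NT\to0$.

Choose rationals $v_\pm\to\pm1$ with $t(\tau v_\pm)$ rational, and rationals $\lambda_T\to\lambda$. Let $\gamma(v)=t(\tau v)$ on $[v_-,v_+]$. Continue $\gamma$ affinely beyond $v_\pm$, with slope $\tau t'(\tau v_\pm)\mp\lambda_T\tau^2$. This function is concave, since $\lambda>0$.

We are going to complete $h$, and to construct a $T'$-profile $q$, with $\alpha$ in the role of $\beta$. Put
$$\mu_v=(\beta w-Bh)dx+Twh(\delta_a+\delta_b),\qquad\nu=(\alpha-q/2)dv+T'q(\delta_c+\delta_{-c}),$$
\begin{equation}\label{Lam}
\Lambda(f)=\int\!\!\int f\,d\mu_v\,q\,dv+\int\!\!\int f\rho\,dx\,d\nu .
\end{equation}
Split the rectangle $[a,b]\times[-c,c]$ into four regions:
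\begin{gather*}
\Omega_0=\{x<\gamma\},\qquad\Omega_1=\{x>\gamma,\ v_-<v<v_+\},\\
\Omega_+=\{x>\gamma,\ v>v_+\},\qquad\Omega_-=\{x>\gamma,\ v<v_-\}.
\end{gather*}
Let $\Lambda_0,\Lambda_1,\Lambda_\pm$ be the corresponding parts of $\Lambda$. We arrange that each of them annihilates affine functions. We take $q=2$ on $[v_-,v_+]$, so that $\nu=0$ there and
\begin{equation}\label{ruled}
\Lambda_1(f)=2\int_{v_-}^{v_+}\!\!\int_{\gamma(v)}^bK(x,\tau v)f_{xx}\,dv,\qquad K>0\text{ for }\gamma<x<b .
\end{equation}

\emph{Step 2. The base.} For $v\ge v_+$, give $q$ kinks of size $1/T'$ at $2T'$ distinct rational points of $[v_+,v_++1/T]$, one of which is $v_+$. Add kinks of size $1/(2T')$ where $\alpha$ jumps, and kinks of size $1/T'$ at a set $Z'_T$ near $c$. We require that $T'q(c)$ be a given rational converging to $-V'(c)$, and that $\Lambda_+(\varphi)=0$ for
$$\varphi=1,\qquad\varphi=v,\qquad\varphi=\tau^{-2}(x-\bar x_0-\bar x_1\tau v).$$
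Here $\bar x_0,\bar x_1$ are computed from the rational $h$, so they are rational.

For each $\varphi$, the two inner integrals in \eqref{Lam}, taken over $[\gamma(v),b]$, are rational polynomials in $v$ of bounded degree. Note that $\tau^{-2}(t(\tau v)-\gamma(v))\to\theta(v)$, and that $\gamma$ differs from $t+t'(0)\tau v$ by $\tau^2$ times a convergent affine function. So, with $R=\int_t^b\rho\,dx>0$, these pairs of polynomials converge to
$$(0,R),\qquad(0,Rv),\qquad\big((t-\bar x_0)\mu_*\theta,\ \tfrac12\Phi''(0)v^2+\text{affine}\big).$$
In the model $\nu=V''$, so the limiting equations hold by \eqref{third}.

Once $q(c)$ is fixed, $q$ enters the three equations through its integrals against polynomials. Their limits have degrees exactly $0$, $1$ and $2$, because the last has leading coefficient
$$\tfrac12(t-\bar x_0)\mu_*t''(0)-\tfrac14\Phi''(0)>0 .$$
Hence, in the limit, a kink contributes to our four equations polynomials of degrees $1,2,3,4$ in its position. Lemma \ref{arith}(b), applied to $\kappa'$ and $T'$, gives $Z_T'$. The part $v\le v_-$ is treated in the same way.

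\emph{Step 3. The left half.} Start from $h_0(x,\tau v)$. Put kinks of size $1/(2T)$ on the lines where $\beta$ jumps, with the $\eta_j$ approximated in $\frac2D\Z$. Put $n_T$ kinks of size $1/T$ on parallel lines $x=\xi+\delta v$. Here $n_T/T$ tends to the mass of $\kappa''$, and $\delta\in\{2/D,4/D\}$. Let $p_i=T^{-1}\sum(\xi-a)^i$. We determine $p_1$ by requiring that $Twh(a,0)$ be a given rational converging to $m'$. Since $\sum\eta_j\to0$ and $T(\tau+\delta)\to0$, we get $Twh(a,v)\to m'$ uniformly in $v$.

Fix $j$ with $\eta_j\neq0$ in the model. The numbers $\Lambda_0(\varphi)=\Lambda(\varphi)$, for $\varphi=1,x,v$, are rational polynomials in $(\xi_j,p_2,p_3,p_4)$, affine in the $p_i$. Their coefficients converge. By \eqref{left}, the limits vanish at the values given by the model. There the Jacobian in $(\xi_j,p_3,p_4)$ is invertible. Indeed, $p_3$ and $p_4$ act triangularly on the first two equations, as in \eqref{kink}, and do not act on the third, since $q$ is even in the limit. The derivative of the third in $\xi_j$ is $\pm\frac12\eta_j\int v^2q\ne0$. So the equations have real solutions converging to the model.

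We claim that, for one of the two values of $\delta$, the three equations have an invertible linear part in $(p_2,p_3,p_4)$. Put $d\nu_1=q\,dv-d\nu$. For affine $\varphi$, the second derivative in $\xi$ of the contribution of a kink is $T^{-1}$ times
$$\int\varphi(\xi+\delta v,v)\big[(\xi+\delta v)d\nu_1-q\,dv\big].$$
Suppose this vanishes for all $\xi$. Since $\int d\nu_1\to\int q>0$, we get $\varphi_x=0$. Then
$$\int\varphi\,d\nu_1=0,\qquad\int\varphi\,(\delta v\,d\nu_1-q\,dv)=0 .$$
The determinant of this $2\times2$ system is affine in $\delta$. Its slope tends to $\int q\cdot(\int v^2q-2\int V)$, which is positive by \eqref{base}. This proves the claim.

We can therefore replace $\xi_j$ by a very close rational, and solve exactly for rational $p_2,p_3,p_4$ that still converge to the moments of $\kappa''$. Lemma \ref{arith}(a) provides the kinks.

\emph{Step 4. The polytope.} In coordinates $(x,Y_1,S,Y_2,Z)$, with $v=DS$, let
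$$P=\{a\le x\le b,\ |v|\le c,\ |Y_1|\le Th,\ |Y_2|\le Tq,\ |Z|\le Tx\},\qquad A=\frac3{2T}.$$
The function $h$ is concave in $(x,v)$. For each $v$ its slopes in $x$ are those of one fixed $T$-profile. The slopes of $Th$ in $S$ are integers, by the choices of $N$, $\eta_j$ and $\delta$. So the matrix of normals at each vertex is block triangular with unimodular blocks, and $P$ is Delzant.

Rescale $Y_1,Y_2,Z$ by $T$, and remove $Z$ by Lemma \ref{red}(ii). Up to a common factor, the interior density becomes $-(B+w/2)$. The facets over $h$ and $q$ have densities $\beta w$ and $\alpha w$, and those at the ends of the $x$- and $v$-intervals have densities $Tw$ and $T'w$. Next remove $Y_1$ and then $Y_2$ by Lemma \ref{red}(i). This requires
$$2\beta w>\Big(B+\frac w2\Big)h,\qquad\frac{2\alpha}q>\frac12+\frac Bw-\frac\beta h .$$
Both hold for large $T$ by \eqref{base} and \eqref{margin}. The resulting functional is \eqref{Lam}. It remains to prove Proposition \ref{five} for $\Lambda$.

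\subsection{The estimate}
Let $\Omega$ be one of $\Omega_0,\Omega_\pm$. Let $I$ be its range of $v$, and let $I_v$ be its horizontal sections. Put $\omega=q$ for $\Omega_0$, and $\omega=q(2-q)$ for $\Omega_\pm$. Let $W(v)=\int|v-v'|\omega(v')dv'$, where the integral is over the part of $I$ lying beyond $v$ as seen from the midpoint of $I$. Define
$$\mathcal N(f)=\int_I\omega\int_{I_v}\dist(x,\partial I_v)^2f_{xx}\,dv+\int_J\chi\int_IWf_{vv}\,dx .$$

\begin{lem}\label{poinc}
For convex $f$ there is an affine $\varphi$ with $\int_\Omega|f-\varphi|\,\omega\le C\mathcal N(f)$.
\end{lem}

\begin{proof}
Take a fixed interval $J'$ on which $\chi\ge c_0$, and a short fixed interval $I'$ around the midpoint of $I$. On $J'\times I'$, the quantity $\mathcal N(f)$ controls the mass of $f_{xx}+f_{vv}$, hence of $|D^2f|$. The Poincar\'e inequality gives $\varphi$ with $\int_{J'\times I'}|f-\varphi|\le C\mathcal N(f)$.

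For a convex function $k$ of one variable, Taylor's formula at a suitable point of $I'$ gives
$$\int_I|k|\,\omega\le C\Big(\int_{I'}|k|+\int_IWk''\Big).$$
Apply this to $f-\varphi$ on the vertical lines through $J'$. Then apply the same inequality, with weight $1$, on each $I_v$, and integrate against $\omega\,dv$.
\end{proof}

\begin{lem}\label{coer}
For large $T$, each of $\Lambda_0,\Lambda_\pm$ is bounded below on continuous convex functions by $c_0\mathcal N$, where $\mathcal N$ belongs to the same region.
\end{lem}

\begin{proof}
It suffices to write the functional as $\Lambda'(f)+\int_\Omega fE$, where $\Lambda'$ annihilates affine functions, $\Lambda'\ge c_0\mathcal N$, and $|E|\le o(1)\omega$. For then $E$ annihilates affine functions too, and Lemma \ref{poinc} absorbs it.

\emph{The term with $\nu$.} Consider $v>v_+$, on either side of the crease. Let $\omega_+,W_+$ be the weights of $\Omega_+$. Write $\nu=\tilde V''+\psi\,dv$ there, with $\tilde V$ vanishing outside $[v_+,c]$. We may take $\psi=o(1)$, supported in a fixed compact subset of $(1,c)$. Then $\tilde V\to V$ in $C^1$, and $\tilde V''=(2-q)/2$ near $v_+$. Hence $\tilde V\ge c_0W_+$.

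Write $\rho(x,c)=\rho_1(x)+c_0\chi(x)$ with $\rho_1\ge0$. Let $X_v:I_c\to I_v$ be the increasing affine bijection, and put $\hat\rho(\cdot,v)=(X_v)_*\rho_1+c_0\chi$. For fixed $x$ the points $(X_v(x),v)$ lie on a straight line, so
$$\int\!\!\int f\hat\rho\,dx\,d\tilde V''\ge c_0\int\chi\int W_+f_{vv}\,dx .$$
The function $\rho$ is uniformly Lipschitz in $x$, while $\rho_v=o(1)$ and $\gamma'=o(1)$. So $|\rho-\hat\rho|\le o(1)(c-v)$, and in particular the atom of $\nu$ at $c$ produces no error. By concavity of $q$ we have $(c-v)|\alpha-q/2|\le C\omega_+$. The total error is therefore $o(1)\omega_+$, which is also $o(1)q$. The same holds for $v<v_-$.

\emph{The term with $\mu_v$ in $\Omega_+$.} Since $t(\tau v)-\gamma(v)=O(\tau^2(v-v_+))$, the mass and first moment of $\mu_v$ on $I_v$ are of this order. Thus $\mu_v=\tilde K''+e\,dx$ on $I_v$, where $\tilde K$ vanishes outside $I_v$, and $e=O(\tau^2(v-v_+))$ is supported in $J$. The functions $\tilde K$ converge in $C^1$ to the model $K$, and $\tilde K''\ge c_0$ near $\gamma$. So $\tilde K\ge c_0\dist(x,\partial I_v)^2$. Since $2-q\ge(v-v_+)/T'$, we have $q|e|\le C\tau^2T'\omega=o(1)\omega$. This finishes $\Omega_+$, and $\Omega_-$ is the same.

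\emph{The term with $\mu_v$ in $\Omega_0$.} Choose affine functions $\ell(v)\to c_2$ such that $q\cdot(v^2-\ell)=U''$, with $U$ vanishing outside $[-c,c]$. The signs of $U''$ are $+,-,+$, so $U>0$ inside. Near the ends $U''\ge c_0q$. Hence $U\ge c_0W$. By \eqref{left} and the convergence to the model,
$$\mu_v=\tilde K''+\epsilon_0(v^2-\ell)\chi\,dx+e\,dx\quad\text{on }I_v,$$
with $e=o(1)$ supported in $J$ and $\tilde K\ge c_0\dist(x,\partial I_v)^2$. After integration against $q\,dv$, the first two terms control the two parts of $\mathcal N$. The last is an error of size $o(1)\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{five}]
By \eqref{ruled} and Lemma \ref{coer}, $\Lambda\ge0$ on continuous convex functions. Suppose $\Lambda(f)=0$. By Lemma \ref{poinc}, $f$ is affine on each of $\Omega_0,\Omega_\pm$, and we may assume $f=0$ on $\Omega_0$. By \eqref{ruled}, $f_{xx}=0$ on $\Omega_1$. Convexity then makes $f_x$ a constant $k$ there, and continuity gives $f=k(x-\gamma)_+$ everywhere. Conversely, this function is convex for $k\ge0$, and all four parts of $\Lambda$ vanish on it. Step 4 and Lemma \ref{red} transfer these statements to $L$.
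\end{proof}

\section{General test configurations}

Let $(\cM,\cH)$ be a normal test configuration for $(M,H)$, with central fibre $\cM_0=\{z=0\}$. We allow $\cH$ to be a relatively ample real Cartier divisor, equal to the closure of $H\times\mathbb C^*$ plus a real combination of the components of $\cM_0$. The invariant $\DF$ is given by the usual intersection formula ([BHJ], [TZ]).

\begin{prop}\label{tc}
Suppose that $A$ is constant and $L\ge0$ on continuous convex functions. Then $\DF\ge0$. If $\DF=0$, then $\cM$ is a product in each of the following cases.

{\rm(a)} $\cH$ is rational, and every rational PL null function is affine.

{\rm(b)} Every null function whose gradient lies in $\Z^n$ almost everywhere is affine.
\end{prop}

\begin{proof}
\emph{Step 1. A lower bound for $\DF$.} After a dilation, $P$ has a unimodular triangulation [KKMS]. Subdivide each simplex of $kP$ into $k^n$ unimodular simplices in the standard way. The mean of a convex function over a simplex is at most the mean of its values at the vertices. When these inequalities are added, a lattice point off the original codimension two skeleton gets weight $1$ in the interior of $kP$ and $\frac12$ on its boundary. Hence, for continuous convex $f$,
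\begin{equation}\label{EM}
\sum_{m\in kP\cap\Z^n}f(m/k)\ge k^n\int_Pf+\frac{k^{n-1}}2\int_{\partial P}f\,d\sigma-o(k^{n-1}).
\end{equation}
This estimate is known; see [LSY].

For $0\ne s\in R_k=H^0(M,kH)$, let $\ini(s)\in kP\cap\Z^n$ be its lexicographically least exponent. Let $\wt(s)$ be the largest real $p$ such that $\operatorname{div}(s)+k\cH-p\cM_0\ge0$ on $\cM$, where $s$ is regarded as a rational function. This is a linearly bounded multiplicative filtration. Let $G$ be the least upper semicontinuous concave function on $P$ with $kG(\ini(s)/k)\ge\wt(s)$ for all $s$. It is bounded, hence continuous on the polytope $P$. By [BC], the sum of the weights on $R_k$ is $k^{n+1}\int_PG+o(k^{n+1})$. Put $f=-G$.

By Dirichlet's theorem there is a sequence of $k\to\infty$ with $k\cH=\cH_k+o(1)$ and $\cH_k$ Cartier. If $\cH$ is rational, we replace $H$ by a multiple and take all $k$, with $\cH_k=k\cH$. For $p\in\Z$ let $F^p\subset R_k$ consist of the $s$ with $z^{-p}s\in H^0(\cM,\cH_k)$. Put
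$$g_k(m)=\max\{p:m\in\ini(F^p)\},\qquad\Delta_k(m)=kG(m/k)-g_k(m)\ge-o(1).$$
By Fujita vanishing and Riemann--Roch, as in [BHJ], the total weight is $\sum g_k(m)=b_0k^{n+1}+b_1k^n+o(k^n)$, and $|P|\DF=Ab_0-2b_1$. Here $b_0=\int_PG$. So \eqref{EM} gives
$$|P|\DF\ge L(f)+2\limsup k^{-n}\sum_m\Delta_k(m)\ge0 .$$

\emph{Step 2. $G$ is affine.} From now on $\DF=0$. Then $f$ is null, and
\begin{equation}\label{defect}
\sum_m|\Delta_k(m)|=o(k^n).
\end{equation}
So in any ball we find points $m/k$ such that $\Delta_k$ is small at $m$ and at its $n$ neighbours $m+e_i$. As $g_k$ takes integer values, $\nabla f\in\Z^n$ wherever $f$ is differentiable. In case (b), $f$ is therefore affine.

Suppose that $\cH$ is rational. In the interior, $f$ is locally a finite maximum of functions $\langle l,x\rangle+l_0$ with $l\in\Z^n$. By \eqref{defect}, $\dist(kl_0,\Z)\to0$ as $k\to\infty$, so $l_0\in\Z$. The values of these functions at the vertices of $P$ form a set of integer vectors that is bounded above. By Dickson's lemma it has finitely many maximal elements. So $f$ is a rational PL function. Hence it is affine in case (a) too, and its coefficients are integers whenever $\cH$ is rational.

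\emph{Step 3. Reduction to rational $\cH$.} Let $B_k=\bigoplus_pF^p/F^{p+1}$, which equals $H^0(\cM_0,\cH_k)$ for large $k$. For nonzero $a\in F^p/F^{p+1}$, let $\nu(a)$ be the largest value of $\ini$ on the lifts of $a$. Then $g_k(\nu(a))=p$. On the homogeneous elements of a graded subspace of dimension $j$, the function $\nu$ takes exactly $j$ values.

The scheme $\cM_0$ has no embedded components. If it is reducible, it has invariant ideals $I_1,I_2$ with $I_1I_2=0$, each with $n$-dimensional support. The spaces $H^0(I_i\otimes\cH_k)$ have dimension at least $c_0k^n$. By \eqref{defect} they contain homogeneous elements $a_i$ with $\Delta_k(\nu(a_i))<\frac13$. Let $p_i$ be their weights, and let $s_i$ be lifts with $\ini(s_i)=\nu(a_i)$. Since $a_1a_2=0$, we have $\wt(s_1s_2)\ge p_1+p_2+1-o(1)$. Since $G$ is affine, $\wt(s_1s_2)<p_1+p_2+\frac23$. This is a contradiction, so $\cM_0$ is irreducible. Adding a real multiple of $\cM_0$ to $\cH$ does not change $\DF$, and so we may assume that $\cH$ is rational.

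\emph{Step 4. $\Delta_k$ vanishes.} Now $\Delta_k$ is a nonnegative integer. Call a nonzero homogeneous element $a$ of $B=\bigoplus B_k$ \emph{good} if $\Delta_k(\nu(a))=0$. As $G$ is affine and $g_k\le kG$, a product of good elements is nonzero and good, and $\nu$ is additive on them. Choose one good element for each good value of $\nu$, and let $W_k\subset B_k$ be their span. Its nonzero homogeneous elements are good, and its codimension is $o(k^n)$ by \eqref{defect}.

The ring $B$ is the quotient of the normal domain $\bigoplus H^0(\cM,k\cH)$ by $z$. So every nonzero homogeneous ideal of $B$ has dimension $n+1$, and hence meets some $W_j$. Thus each nonzero homogeneous element has a good multiple, and it follows that $B$ is a domain.

Fix $k$. By counting codimensions, there is a good $a'$ of some large degree $j$ with $a'B_k\subset W_{j+k}$. For homogeneous $a\in B_k$ put $\hat\nu(a)=\nu(aa')-\nu(a')$. This does not depend on the choice of a good $a'$ with $aa'$ good, and it is additive in $a$. The weight of $a$ is $kG(\hat\nu(a)/k)$, and $\hat\nu$ takes $\dim B_k$ values on $B_k$.

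These values lie in $kP$. Indeed, $\{a'\in W_j:a^ja'\in W_{j(k+1)}\}$ has codimension $o(j^n)$ in $B_j$. So $m+j\hat\nu(a)\in j(k+1)P$ for all but $o(j^n)$ lattice points $m\in jP$. Letting $j\to\infty$ gives $P+\hat\nu(a)\subset(k+1)P$, that is, $\hat\nu(a)\in kP$.

Consequently $\hat\nu$ takes each value in $kP\cap\Z^n$, and the total weight of $B_k$ is $\sum kG(m/k)$. Hence $\Delta_k\equiv0$.

\emph{Step 5. $\cM$ is a product.} We may assume that $\cH$ is relatively very ample and that $R_1$ generates $\bigoplus R_k$. Choose a homogeneous basis $a_m$ of $B_1$ with $\nu(a_m)=m$ and with lifts of leading coefficient $1$. By Step 4, two monomials of equal degree in the $a_m$ with the same sum of exponents differ by a combination of monomials with larger sums. So a suitable diagonal one-parameter subgroup degenerates $\cM_0$ to a scheme satisfying the binomial equations of $M$. The Hilbert polynomials agree, so this limit is $M$. Thus each of the points $[M]$, $[\cM_0]$ of the Hilbert scheme lies in the closure of the $GL(R_1)$-orbit of the other, and the two orbits coincide.

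Let $\varrho$ be the one-parameter subgroup defining $\cM$. The points of this smooth orbit that flow to $[\cM_0]$ under $\varrho$ form the orbit of $[\cM_0]$ under the unipotent group $\{u:\varrho(z)u\varrho(z)^{-1}\to1\}$. So $\varrho$ can be conjugated, without changing its filtration, to a subgroup fixing $[M]$. Hence $\cM$ is a product.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{equiv}]
Continuous convex functions are uniform limits of rational PL convex functions, so $L\ge0$ on them. Apply Proposition \ref{tc}(a).
\end{proof}

By Lemma \ref{red}(ii), replacing $P$ by $P\times[-1,1]$ adds $1$ to $A$. It preserves the nonnegativity of $L$ and the description of the null functions. It is therefore enough to treat the lowest dimension in each theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Take the polytopes of Proposition \ref{irr}. If the sum of an affine function and $k(x-t)_+$ is a rational PL function, then $k$ and $kt$ are rational, so $k=0$. Hence both manifolds are relatively K-polystable. The threefold has $A$ constant, so it is K-polystable by Theorem \ref{equiv}. By Lemma \ref{nomin}, $\mathcal F$ has no weak minimizer on either of them.
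\end{proof}

\begin{proof}[Proof of Theorem \ref{curved}]
Take the polytope of Proposition \ref{five}. On an open set, the gradient of a non-affine null function is continuous and non-constant. So such a function is not PL, which gives (1). Its gradient does not lie in $\Z^n$ almost everywhere, so Proposition \ref{tc}(b) gives (2). Lemma \ref{nomin} gives (3).
\end{proof}

\end{document}
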